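\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{question}{Open Question}
\newcommand{\out}{\operatorname{out}}
\newcommand{\bag}{\operatorname{bag}}
\newcommand{\nxt}{\operatorname{next}}

\begin{document}
\title{Spanning Tree Covers for Planar Graphs:\\ Stretch $1+\epsilon$ with a Constant Number of Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A \emph{spanning tree cover} of stretch $\alpha$ for a weighted graph $G$ is a set of spanning trees of $G$ such that any two vertices $u,v$ are at distance at most $\alpha\cdot d_G(u,v)$ in one of them. Planar graphs were known to have such covers with stretch $3$ and $O(\log n)$ trees \cite{GKR04}, and with stretch $1+\epsilon$ and $O(\epsilon^{-1}\log^2n)$ trees \cite{ES25}. A number of trees independent of $n$ was known only when the trees may use edges outside the graph \cite{CCLMST23}.

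We prove that every weighted planar graph has a spanning tree cover of stretch $1+\epsilon$ whose size depends only on $\epsilon$. The same holds for graphs of bounded genus and for graphs of bounded treewidth. It follows that these graphs have path-reporting $(1+\epsilon)$-approximate distance oracles with linear size and constant query time.
\end{abstract}

\section{Introduction}

\subsection{Tree Covers of Constant Size}

Let $G=(V,E)$ be a connected $n$-vertex graph with positive edge weights. A set $\mathcal T$ of spanning trees of $G$ is a \emph{spanning tree cover} of \emph{stretch} $\alpha$ and \emph{size} $|\mathcal T|$ if
\[\min_{T\in\mathcal T}d_T(u,v)\le\alpha\cdot d_G(u,v)\qquad\text{for all }u,v\in V.\]
Gupta, Kumar and Rastogi \cite{GKR04} obtained stretch $3$ with $O(\log n)$ trees for planar graphs, and stretch $1$ with $O(t\log n)$ trees for treewidth $t$. Elkin and Shabat \cite{ES25} reached stretch $1+\epsilon$ for all path-separable graphs. For planar graphs they use $O(\epsilon^{-1}\log^2n)$ trees. Their later work \cite{ES26} improves the tradeoffs for larger stretch, with sizes that still grow with $n$.

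For \emph{non-spanning} covers, whose trees only have to dominate the metric, the dependence on $n$ can be removed. Chang et al.\ proved this for stretch $1+\epsilon$ in planar and bounded-treewidth graphs \cite{CCLMST23}, and then in minor-free graphs \cite{CCLMST24}. Such trees give distance estimates, but their paths are not paths of $G$. Spanning covers of constant size were found for doubling graphs \cite{CCLST25}, a family that does not contain all trees.

\begin{question}\label{q}
Do planar graphs admit \textbf{spanning} tree covers with stretch $1+\epsilon$ and size independent of $n$?
\end{question}

To our knowledge this was open even for an arbitrary constant stretch, and even for graphs of bounded treewidth. We answer it in the affirmative.

\begin{theorem}\label{thm:planar}
For every $\epsilon>0$, every connected weighted planar graph has a spanning tree cover with stretch $1+\epsilon$ and size $O_\epsilon(1)$.
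\end{theorem}

\begin{theorem}\label{thm:tw}
For every $\epsilon>0$ and $t$, every connected weighted graph of treewidth at most $t$ has a spanning tree cover with stretch $1+\epsilon$ and size $O_{\epsilon,t}(1)$.
\end{theorem}

See Table \ref{tab}. The hidden constants are very large, and we do not try to optimize them. We do not settle the question for general minor-free graphs.

\begin{table}[ht]
\centering
\begin{tabular}{|l|l|l|l|l|}
\hline
\textbf{Graph Family}&\textbf{Stretch}&\textbf{Number of Trees}&\textbf{Spanning?}&\textbf{Source}\\\hline
Planar&$3$&$O(\log n)$&YES&\cite{GKR04}\\
&$1+\epsilon$&$O(\epsilon^{-1}\log^2n)$&YES&\cite{ES25}\\
&$1+\epsilon$&$O_\epsilon(1)$&NO&\cite{CCLMST23}\\
&$\boldsymbol{1+\epsilon}$&$\boldsymbol{O_\epsilon(1)}$&\textbf{YES}&\textbf{New}\\\hline
Genus $g\ge1$&$1+\epsilon$&$O(g\epsilon^{-1}\log^2n)$&YES&\cite{ES25}\\
&$\boldsymbol{1+\epsilon}$&$\boldsymbol{O_\epsilon(g)}$&\textbf{YES}&\textbf{New}\\\hline
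Treewidth $t$&$1$&$O(t\log n)$&YES&\cite{GKR04}\\
&$1+\epsilon$&$O_{\epsilon,t}(1)$&NO&\cite{CCLMST23}\\
&$\boldsymbol{1+\epsilon}$&$\boldsymbol{O_{\epsilon,t}(1)}$&\textbf{YES}&\textbf{New}\\\hline
\end{tabular}
\caption{Previous and new tree covers with small stretch.}\label{tab}
\end{table}

\subsection{Applications}

Thorup's path-reporting $(1+\epsilon)$-approximate distance oracle for planar graphs has superlinear size \cite{Tho04}. Linear size with constant query time was later achieved for distance estimates \cite{LW21,CCLMST23}. Our covers give these optimal bounds together with path reporting. They also give planar graphs a constant number of spanning trees that have stretch $1+\epsilon$ and constant lightness. See Section \ref{sec:app}.

\subsection{A Technical Overview}

With constantly many trees, one tree must serve unboundedly many distance scales. Serving a short pair diverts the long paths that pass nearby. If each scale lengthens them by a small constant fraction, the total error is unbounded. In doubling graphs this is avoided by protecting a few shortest paths in each cluster \cite{CCLST25}, in the spirit of the highways of \cite{AN19}. A planar cluster may carry exponentially many paths that branch as in a binary tree, and they cannot all be protected.

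We partition the graph into shortest paths, called \emph{legs}, which form an elimination tree of bounded width. Every shortest path can be approximated by a walk along legs, and a leg runs far from its ancestors except near its ends. The trees are built from small scales to large ones by local \emph{tasks}, each of which connects a region to a center. A task is harmless to a walk that runs straight along a leg. It is also harmless to a walk that passes through a dense sequence of bottlenecks, since such a walk must go through the center.

At the remaining places, the walk turns off a long leg, or sees a second route at a distance comparable to the scale. As the width is bounded, these places have linear total length, \emph{summed over all scales}. We distribute them among the trees by a counter that advances only at such places. Each tree then receives an $\epsilon$-fraction of the total error, on every shortest path simultaneously.

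For bounded treewidth, every pair is served by some task. For planar graphs, we show that the pairs that are not served directly keep their distances, up to $1+\epsilon$, in a contraction of bounded treewidth.

\subsection{Related Work}

Non-spanning covers of path-separable graphs were constructed in \cite{BFN22}. Le et al.\ \cite{LPTT26} showed that three non-spanning trees give constant stretch in minor-free graphs. Our decomposition descends from shortest-path separators \cite{LT79,Tho04} and from partitions into geodesics \cite{PS21}. The greedy selection of tasks resembles the tree-ordered nets of \cite{FFI24}. We use the metric weak coloring numbers of Bourneuf and Pilipczuk \cite{BP25} as a black box.

\subsection{Organization}

Section \ref{sec:pre} contains preliminaries. Section \ref{sec:legs} constructs the legs, Section \ref{sec:col} the counter, and Section \ref{sec:tasks} the trees. Theorems \ref{thm:tw} and \ref{thm:planar} are proved in Sections \ref{sec:tw} and \ref{sec:planar}, and Section \ref{sec:app} derives their consequences.

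\section{Preliminaries}\label{sec:pre}

Throughout, $G$ is planar or has treewidth at most $t$, and $\beta\le10^{-3}$ is a small multiple of $\epsilon$. We write $d=d_G$, and $|P|$ for the length of a walk $P$. By perturbing the weights we assume that shortest paths, or \emph{geodesics}, are unique. Thus two geodesics meet in a subpath, if at all. It suffices to construct spanning forests, since they extend to spanning trees.

The constants in $O(\beta)$, and later in $O(\omega)$, are absolute. Other hidden constants may depend on $\beta$, $t$ and previously fixed parameters, but never on $G$.

Given an ordered partition of $V$, a part $A$ is \emph{weakly $L$-reachable} from a part $B$ if some path of length at most $L$ from $B$ to $A$ avoids all parts earlier than $A$.

\begin{theorem}[\cite{BP25}]\label{thm:bp}
For $\sigma>0$, every weighted $K_h$-minor-free graph has an ordered partition into parts of strong diameter at most $\sigma$ such that, for all $L>\sigma$, the number of parts weakly $L$-reachable from any part is bounded by a function of $h$ and $L/\sigma$.
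\end{theorem}

\begin{lemma}\label{lem:ruler}
For $\sigma>0$ and $\Lambda\ge1$, there is a coloring of $V$ with $O_\Lambda(1)$ colors with the following property. For $1\le\Theta\le\Lambda$, any color, and any geodesic $P$ of length at most $\Lambda\sigma$, the vertices of $P$ within distance $\Theta\sigma$ of that color lie in two subpaths of length at most $10\Theta\sigma$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:bp} and put $L=4\Lambda\sigma$. If two parts are weakly $L$-reachable from a common part, then the earlier one is weakly $(2L+\sigma)$-reachable from the later one. So we can greedily assign $O_\Lambda(1)$ names to the parts so that any two such parts have different names. Let $d_A(v)$ be the distance from $v$ to $A$ after deleting the parts earlier than $A$. The color of $v$ lists the name of $A$ and $\lfloor d_A(v)/\sigma\rfloor$, for all $A$ with $d_A(v)\le L$.

Join each relevant $p\in P$ to a vertex $v_p$ of the given color by a path of length at most $\Theta\sigma$. Let $A$ be the earliest part that meets $P$ or these paths, and let $q\in P$ be a point where it is attached. Then $|d_A(v_p)-d(p,q)|\le(2\Theta+1)\sigma$ for all $p$, and all $v_p$ have the same value $\lfloor d_A(v_p)/\sigma\rfloor$.
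\end{proof}

\section{Leg Decompositions}\label{sec:legs}

A \emph{leg decomposition} is a partition of $V$ into geodesics, called \emph{legs}, arranged in a rooted tree so that the ends of every edge lie on comparable legs. For a vertex $v$, let $X_v$ be its leg, and let $V_v$ be the union of $X_v$ and its descendants. Write $u\preceq v$ if $u\in V_v$, and $u\prec v$ if moreover $X_u\ne X_v$. Then $u$ is \emph{younger} and $v$ is \emph{older}. We use the same notation for legs. Every connected set has a unique oldest leg, its \emph{top}.

The \emph{exits} $\partial v$ are the vertices outside $V_v$ with a neighbor in $V_v$. The set $\bag(v)$ consists of $X_v$ and the legs that meet $\partial v$. Let $e(v)$ be the end of $X_v$ nearest to $v$, and put
\[s(v)=d(v,e(v)),\qquad \out(v)=d(v,V\setminus V_v).\]
Vertices $u,v$ on different legs satisfy $d(u,v)\ge\min\{\out(u),\out(v)\}$.

A \emph{step} is a geodesic from some $v$ to $\partial v$ that lies in $V_v$ except for its last vertex. A \emph{bypass} of a geodesic $P$ is a walk with the same ends and length at most $(1+10\beta)|P|$, divided into \emph{parts}. Each part is a subpath of a leg, an edge, or a geodesic called a \emph{gap}. The gaps must have total length at most $6\beta|P|$.

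\subsection{The Construction}

\begin{theorem}\label{thm:legs}
There are $w,N=O(1)$ and a leg decomposition such that:
\begin{enumerate}
\item $|\bag(v)|\le w$ for all $v$.
\item $\out(v)\ge\beta s(v)$ for all $v$. In the bounded-treewidth case, $\out(v)\ge\beta|X_v|$.
\item Every step has a bypass with at most $N$ parts.
\end{enumerate}
\end{theorem}

\begin{proof}
We work in rounds. A round takes a component $C$ of the unassigned vertices and chooses $O(1)$ legs in $C$, each a child of the previous one. The components of the remainder are processed below the last of these legs. So $\out$ on a new leg is the distance to $V\setminus C$ and to the earlier legs of the round. Certain components are \emph{reduced}, including $V$ itself. They are adjacent to at most $2t+2$ legs, or $24$ in the planar case. Put
\[\xi=\beta^2/100,\qquad h_0=\lceil3/\beta^2\rceil,\qquad\theta=(\xi/2)^{h_0+3}.\]

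\paragraph{A round on a reduced component.}
Begin with a one-vertex leg. A \emph{segment} is a geodesic with ends $a\in X$ and $b\in Y$, for legs $X\prec Y$, whose interior is younger than $X$. Its \emph{apex} is $c=e(a)$. If its length is $\ell$, then $d(a,c)\le\ell/\beta$. It \emph{crosses} $C$ if its interior lies in $C$ and its ends do not. Such a segment is \emph{served} if $\ell\in[\theta\zeta,\zeta/\theta]$, where $\zeta$ is $d(c,Y)$ or the distance from $c$ to some end of $X$ or $Y$.

For fixed $X,Y,c,\zeta$, the ends $a,b$ lie on two geodesics, within distance $O(\zeta)$ of $c$. So the served segments form $O(1)$ classes, in each of which corresponding ends are within $\beta\theta\zeta$ of each other. We process one representative $Q$ of each class in turn.

Consider the $m$ legs that are adjacent to $C$ or already chosen in this round, and let $\delta=\beta|Q|/m$. Scan $Q$. On reaching a vertex within distance $\delta$ of one of these legs, skip to the last vertex within $\delta$ of the same leg, using two gaps and a subpath of that leg. This happens at most $m$ times and adds at most $4\beta|Q|$ to the length. Cut each remaining stretch by repeatedly taking a maximal subpath of length at most $\beta\delta$ as a gap, then one edge, and then a maximal subpath of length at most $\delta$ as a new leg.

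This creates at most $m/\beta+m+1$ legs, each with length at most $\delta$ and $\out\ge\beta\delta$. Every segment of the class can move along $X$ and $Y$ to use this route. It thus has a bypass with $O(1)$ parts and gaps of total length at most $5\beta\ell$.

\paragraph{Restoring reducedness for bounded treewidth.}
Contract the legs that are adjacent to $C$ or newly chosen, and take a rooted tree decomposition of width $t$. Mark one node containing each contracted leg, and close the marked set under lowest common ancestors. End the round by making each unassigned vertex of $C$ in a marked bag a leg. The neighbors of each remaining component lie in at most two marked bags. We declare these components reduced.

\paragraph{Restoring reducedness for planar graphs.}
We keep $V\setminus C$ connected for every component $C$. To this end, while $V\setminus C$ and the new legs induce a disconnected graph, take a shortest path between two of its components and make its interior a leg. This leg has $\out\ge s$.

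For a resulting component $C$, contract $V\setminus C$ to a vertex $o$, and label each edge at $o$ by the leg of its original end. By planarity no two labels alternate as $XYXY$ around $o$. So if $m$ legs are adjacent to $C$, the labels form $q\le2m$ maximal intervals. Call $C$ reduced if $q\le24$. Otherwise we perform the following round.

Subdivide the edges at $o$, and attach a pendant vertex to $o$ between every two consecutive intervals. Take a spanning tree formed by the edges at $o$ and a shortest-path forest from $V\setminus C$. By \cite{LT79}, some fundamental cycle in a triangulation has at most $2q/3$ pendant vertices strictly on each side. It passes through $o$. Let $Q_1,Q_2$ be the portions in $C$ of its two tree paths, and let $h(x)=d(x,V\setminus C)$.

If every $x\in Q_2$ has $d(x,Q_1)>h(x)/2$, make $Q_1$ and then $Q_2$ legs. Otherwise let $x$ be the lowest violating vertex, and $P$ a shortest path from $x$ to $Q_1$. The legs are $Q_1$ up to the end of $P$, then $Q_2$ strictly below $x$, and then $P$ without its last vertex. Empty legs are omitted.

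Item 2 is clear except for $P$. Let $v\in P$ be at distance $l$ from $x$. Then $h(v)\ge l$, and $d(v,Q_1)$ is the remaining length of $P$. If $y\in Q_2$ is at distance $l'$ below $x$, then $d(v,y)\ge\max\{l'-l,\ l-l'/2\}\ge l/3$. So $\out(v)\ge s(v)/3$.

The new legs lie on a simple closed curve that leaves $o$ through the same two edges as the cycle. Each new component lies on one side of it, and hence has at most $2q/3+6<q$ intervals. So reduced components recur every $O(1)$ rounds along every branch. Items 1 and 2 follow.

\paragraph{Bypasses.}
A step is a subpath of a leg followed by a segment, so it suffices to treat segments. Call a segment \emph{easy} if it is an edge, or it was served, or its apex $c$ is within $\beta\ell$ of both the segment and $Y$. In the last case we can go along $X$ to $c$, cross a gap to $Y$, and go along $Y$. So every easy segment has a bypass with $O(1)$ parts and gaps of total length at most $5\beta\ell$.

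A segment that is not easy \emph{splits} at the top leg $X'$ of its interior into a subpath $[x,x']$ of $X'$ and two segments, its children. Split recursively. Stop at easy segments, and at segments of depth at least $h_0$ that cross a reduced component. The resulting tree has height $O(1)$. Call a node of length $\ell$ and height $h$ \emph{bad} if the easy leaves and leg subpaths below it have total length at most $\xi^{h+1}\ell$. A bad node is not easy.

Call a segment an \emph{$\eta$-corner} if $d(c,Y)\le\eta\ell$, and every end of $X$ and $Y$ is at distance at most $\eta\ell$ or at least $\ell/\eta$ from $c$. We show by induction that a bad node of height $h$ is a $\theta(2/\xi)^h$-corner, that its children are bad, and that $h<h_0$. Note that the apex of such a corner is more than $\beta\ell$ away from the segment.

A bad leaf was not served, so it is a $\theta$-corner. For an internal bad node, every child of length at least $\xi\ell$ is bad. In particular the longer child is bad; say it contains $x'$. Then $s(x')\ge\beta\ell/3$, and so $\out(x')\ge\beta^2\ell/3$. Since $d(x,x')\le\xi\ell$, the other child also has length at least $\xi\ell$.

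Thus both children are $\eta$-corners, for $\eta=\theta(2/\xi)^{h-1}$. Their apexes and $c$ are pairwise within $3\ell/\beta<\xi\ell/\eta$. The corner property forces the two apexes to be the same end of $X'$, and $c$ to be within $\eta\ell$ of it. Hence the node is a $(2\eta/\xi)$-corner. The apexes of all its descendants are within $\beta\ell/2$ of $c$, so all splitting vertices have $s\ge\beta\ell/2$. Those along one branch are pairwise $\beta^2\ell/2$ apart, which gives $h<h_0$.

If the root were bad, its leaves would be bad and of depth less than $h_0$, which is impossible. So a constant fraction of the root is covered by easy segments and leg subpaths. Repeat this on the other leaves $O(1)$ times, until their total length is at most $\beta\ell$, and declare them gaps.
\end{proof}

\subsection{Refined Walks}

Fix such a decomposition. A geodesic $\gamma$ consists of a subpath of its top leg and two \emph{ascents}, which lead from its ends to that leg. An ascent is a concatenation of steps, whose ends are its \emph{records}. Each record is older than the previous one.

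A subpath $P$ between two records is \emph{parallel} if both its ends are within $\beta|P|$ of one leg. It then has a bypass of the form gap, leg subpath, gap. Select edge-disjoint parallel subpaths greedily, longest first. These and the remaining steps are the \emph{blocks} of the ascent. Every parallel subpath shares an edge with a block that is at least as long.

The \emph{refined walk} $W(\gamma)$ is obtained by replacing every block by its bypass, and every gap $\gamma'$ recursively by $W(\gamma')$. By induction, $|W(\gamma)|\le(1+11\beta)|\gamma|$. All geodesics in this recursion have total length at most $2|\gamma|$.

A block end $p$ is \emph{$(L,K)$-lagging} if there is a vertex $y$ with $d(p,y)\le L$ such that $V_y$ contains $p$ and all block ends up to distance $KL$ after $p$. This holds, in particular, if $d(p,y)\le L$ and $\out(y)>2KL$.

\begin{lemma}\label{lem:lag}
Let $\pi$ be an ascent and $K\ge100/\beta$. The $(L,K)$-lagging block ends can be covered by $n(L)$ subpaths of length $KL$, where, summing over powers of two,
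\[\sum_{L\le L_0}KL\cdot n(L)=O(|\pi|\log K+KL_0).\]
The hidden constant does not depend on $K$.
\end{lemma}

\begin{proof}
Take a maximal $KL$-separated set of lagging block ends $p$. Only $O(1)$ of them are within $KL$ of the end of $\pi$. If a block of length at least $KL/10$ has an end within $KL$ after $p$, charge $KL$ to that block. The charges to one block form a geometric series.

Otherwise, consider a record $z$ at distance between $KL/2$ and $9KL/10$ after $p$. We have $p\preceq z\preceq y$, so the geodesic from $p$ to $y$ meets a leg $Z\in\bag(z)$. The subpath from $p$ to $z$ is not parallel, and therefore $L<d(z,Z)\le2KL$. Charge $KL$ to the steps leaving these records, whose total length is at least $3KL/10$. Each step is charged for $O(w\log K)$ values of $L$.
\end{proof}

For an occurrence $x$ of a vertex on a walk, let $\lambda(x)$ be the distance along the walk to the nearest vertex outside $V_x$. Thus $s(x)\le\lambda(x)/\beta$. A set of occurrences is \emph{separated} if the subwalk between any two of them, $x$ and $y$, leaves $V_x$ or leaves $V_y$. At most one member of such a set has $\lambda=\infty$.

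\begin{lemma}\label{lem:sum}
For a separated set on $W(\gamma)$, the finite values $\lambda(x)$ sum to $O(|\gamma|)$.
\end{lemma}

\begin{proof}
Assign $x$ to the deepest geodesic $\gamma'$ of the recursion whose refined walk contains $x$ and leaves $V_x$. Then $\lambda(x)\le2|\gamma'|$. By separation, the top subpath of $\gamma'$ gets at most one member, and each block $B$ gets at most $2N$. Put $K=100/\beta$. The members with $\lambda(x)\le100K|B|$ contribute $O(|\gamma'|)$.

For any other member, choose a power of two $L$ with $20KL<\lambda(x)\le40KL$. The start of $B$ is $(L,K)$-lagging, as witnessed by $x$. Members with the same $L$ are more than $20KL$ apart along the walk, so there are $O(n(L))$ of them. By Lemma \ref{lem:lag} they also contribute $O(|\gamma'|)$. Now sum over $\gamma'$.
\end{proof}

The next lemma is used only in Section \ref{sec:planar}. An occurrence $x$ on $W(\gamma)$ is \emph{$K$-shaded} if $s(x)\le|\gamma|/K$ and some vertex $y$ within $2s(x)$ of $x$ has $\out(y)\ge Ks(x)$.

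\begin{lemma}\label{lem:shade}
There is $K=O(1)$ such that every separated set of $K$-shaded occurrences satisfies $\sum s(x)\le\beta|\gamma|$.
\end{lemma}

\begin{proof}
Let $f(K)$ be the supremum of $\sum s(x)/|\gamma|$ over all instances with the given $\beta,w,N$. It is non-increasing, and bounded by Lemma \ref{lem:sum}. Fix $K'$ and a power of two $K''$, and let $K\to\infty$. The top subpath contributes at most $|\gamma|/K$. Divide the members in blocks $B$ of $\gamma$ into three types.

Those that lie in a gap $\gamma'$ and have $s(x)\le|\gamma'|/K'$ contribute at most $6\beta f(K')|\gamma|$.

Next take the others with $s(x)\le|B|/K''$. They lie in leg parts, in edges, or in gaps shorter than $K'|B|/K''$. By Lemma \ref{lem:sum} they contribute $O(K'|\gamma|/K'')$.

For each remaining member let $s(x)\in(S/2,S]$, with $S$ a power of two. Put $L=4K''S$ and $K_*=K/(32K'')$. The start of $B$ is within $L$ of a vertex with $\out\ge4K_*L$, so it is $(L,K_*)$-lagging. Two such starts in one subpath of length $K_*L$ are within $L$ of the same leg. If they are at least $L/\beta$ apart, the subpath between them is parallel, and so is a single block. Members with the same $S$ are $\beta S/2$ apart along the walk. Hence each covering subpath accounts for $O(K'')$ members. By Lemma \ref{lem:lag} this type contributes $O(\log K_*/K_*+K''/K)|\gamma|$.

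Letting $K$ and then $K''$ grow gives $\lim f\le6\beta f(K')$ for all $K'$. So $\lim f=0$.
\end{proof}

\section{Balanced Colorings}\label{sec:col}

Fix integers $D\ge1$ and $R\ge40$. Choose constants $\Theta^*,\Lambda,\mu$ in this order, each a sufficiently large power of two. In Sections \ref{sec:col} and \ref{sec:tasks}, $O(\cdot)$ may depend on $D$ and $R$ but not on these three. A \emph{scale sequence} is a finite sequence of powers of two with $\sigma_{j+1}\ge\mu\sigma_j$. We call $j$ a \emph{level}, and when the level is understood we write
\[\sigma=\sigma_j,\qquad\rho=2DR\sigma,\qquad\omega=10^{-6}\sigma.\]

\begin{definition}
Let $p$ be a block end of an ascent $\pi$, and let $I$ be the portion of $\pi$ within distance $100\rho$ of $p$. We call $p$ \textbf{smooth} if $I$ contains no end of $\pi$ and the following hold.
\begin{enumerate}
\item[(S1)] Every block of length at most $\Theta^*\sigma$ that meets $I$ has length at most $\omega$.
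\item[(S2)] Let $a$ be a point of $I$, let $z$ be a record not after $a$, and let $z'$ be a record at least $\omega$ after $a$. Suppose that a path of length at most $100\rho$, lying within $300\rho$ of $p$, starts at a vertex $\preceq z$ and contains a vertex $\succeq z'$. Then it passes within $2\omega$ of $a$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:balance}
Each level has a coloring $\chi$ of $V$ with $O_\Lambda(1)$ colors such that the following holds. Choose one color at each level, an ascent $\pi$, and $1\le\Theta\le\Theta^*$. At level $j$, the non-smooth block ends within $\Theta\sigma_j$ of the chosen color can be covered by $n_j$ subpaths of length $\sigma_j$, where for all $J$,
\[\sum_{j\le J}\sigma_jn_j=O(\Theta^2)\cdot\left(|\pi|/\Lambda+\sigma_J\right).\]
\end{lemma}

\begin{proof}
Let $\tau$ be a small multiple of $\sigma$, depending only on $\beta,D,R$.

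\paragraph{The counter.}
An end $b$ of a leg is a \emph{checkpoint} if every end of every leg in $\bag(b)$ is at distance at most $\tau$ or more than $\Lambda^2\sigma/2$ from $b$. Let $\nxt(x)$ be the youngest checkpoint $b\succ x$ within distance $\Lambda^{3/2}\sigma$ of $x$, if there is one. Ties are broken by a fixed order. The pair $(x,\nxt(x))$ is a \emph{jump} if its distance exceeds $10\tau$. Let $\kappa(x)$ count the jumps in the \emph{chain} $x,\nxt(x),\nxt(\nxt(x)),\dots$. The color $\chi(x)$ consists of $\kappa(x)\bmod\Lambda$ and the color from Lemma \ref{lem:ruler}.

The \emph{position} of a checkpoint $b$ on a path starting in $V_b$ is the first vertex $y\succeq b$ of the path. It lies on a leg of $\bag(b)$. Hence
\begin{equation}\label{eq:gate}
s(y)+d(y,b)\le\Lambda^2\sigma/2\quad\Longrightarrow\quad d(e(y),b)\le\tau.
\end{equation}
We note two consequences.

(a) Take a path of length at most $5\Lambda\sigma$ from $x$ to $z$ inside $V_z$, where $s(z)\le\tau$ and $e(z)$ is a checkpoint. All its vertices have $s\le6\Lambda\sigma/\beta$. By \eqref{eq:gate}, the checkpoints $b$ with $x\prec b\preceq z$ and $d(x,b)\le2\Lambda^{3/2}\sigma$ are in fact within $O(\Lambda\sigma)$ of $x$. So the chain of $x$ visits exactly their legs, in order, until it reaches $X_z$.

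(b) Suppose that a jump has positions $y,y'$ on an ascent, that \eqref{eq:gate} applies to both, and that $y'$ is not the last record. Then $s(y)+d(y,y')+s(y')>8\tau$ and $y\ne y'$. So the steps leaving the records from $y$ to $y'$ have total length at least $4\beta\tau$.

\paragraph{Obstacles.}
A record $z$ is \emph{special} if some end of a leg in $\bag(z)$ is at distance in $[\tau/2,\Lambda^2\sigma]$ from $z$. Since $\mu$ is large, each record is special at no more than $2w$ levels. Fix a power of two $K\ge100/\beta$. The \emph{obstacles} are the ends of $\pi$, the ends of blocks longer than $\Lambda\sigma$, the $(\Lambda\sigma/K,K)$-lagging block ends, and the intervals of length $\Lambda\sigma$ covered by steps leaving special records. By Lemma \ref{lem:lag}, they can be covered by $h_j\ge1$ intervals of length $\Lambda\sigma_j$, with
\begin{equation}\label{eq:obst}
\sum_{j\le J}\sigma_jh_j=O(|\pi|/\Lambda+\sigma_J).
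\end{equation}

A block end is \emph{calm} if it is more than $30\Lambda\sigma$ from every obstacle. The $20\Lambda\sigma$-neighborhood in $\pi$ of the calm block ends consists of $O(h_j)$ \emph{stretches}. In a stretch, every interval of length $2\Lambda\sigma$ contains a non-special record $z$. For such a record $s(z)\le\Lambda\sigma/\beta$, so $s(z)<\tau/2$ and $e(z)$ is a checkpoint.

By (a), a single chain $b_1,b_2,\dots$ runs along the stretch, and its positions include all non-special records. Let $u_j$ be the number of jumps in these chains. By (b), a jump either uses a step of length at least $\beta\tau$, or uses steps of total length $2\beta\tau$ that leave special records. At a given level, a step is used by at most two jumps. Therefore
\begin{equation}\label{eq:jumps}
\sum_j\sigma_ju_j=O(|\pi|).
\end{equation}

\paragraph{Without jumps, a calm block end is smooth.}
Let $p$ be calm, and suppose that no jump has a position within $10\Lambda\sigma$ of $p$. Consecutive distinct positions $y,y'$ there satisfy $d(e(y),e(y'))\le12\tau$ and $d(y,y')\ge\beta s(y)$.

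Consider a maximal sequence of $m$ positions with $s\ge24\tau/\beta$. The two positions that enclose it are at distance at least $24\tau m$, since $\pi$ is a geodesic. Their distance is also at most $48\tau/\beta+12\tau(m+1)$. So $m\le4/\beta+1$. Hence, within $5\Lambda\sigma$ of $p$, consecutive positions are at most $\tau'=200\tau/\beta$ apart, and each is within $\tau'$ of its checkpoint.

Let $I'$ be an interval of $\pi$ within $\Lambda\sigma$ of $p$, and let $P$ be a walk within $\Lambda\sigma/K$ of $p$. Suppose that $P$ starts at a vertex $\preceq$ some record not after the start of $I'$, and contains a vertex $\succeq$ some record not before its end. Let $l\ge4\tau'$, and suppose that $P$ comes within distance $l$ of $I'$ on at most one leg. We claim that
\begin{equation}\label{eq:tube}
|I'|=O\big(\tau'(1+|P|/l)\big).
\end{equation}
Indeed, $p$ is not lagging, so all vertices of $P$ have $\out\le2\Lambda\sigma$. Thus \eqref{eq:gate} applies to the position $y$ on $P$ of each $b_i$ whose position on $\pi$ is interior to $I'$. Outside the exceptional leg this gives $s(y)\ge l/2$. Such vertices lie on at most $1+2|P|/(\beta l)$ legs. The $3\tau'$-neighborhoods of the ends of all these legs cover $I'$, which proves \eqref{eq:tube}.

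Taking $l=\omega$ gives (S2), for small $\tau$. For (S1), steps have length at most $\tau'$. For a parallel block $B$, apply \eqref{eq:tube} to its middle third, its bypass, and $l=|B|/10$. This gives $|B|=O(\tau')$.

\paragraph{Counting.}
Let $p$ be calm, let $d(p,g)\le\Theta\sigma$, and let $Y$ be the top leg of the geodesic from $g$ to $p$. As $p$ is not lagging, $Y$ is younger than a non-special record within $3\Lambda\sigma$ after $p$. By (a), the chains of $g$ and $p$ coincide above $Y$. By (b), each has $O(\Theta)$ jumps before that. So $|\kappa(g)-\kappa(p)|=O(\Theta)$.

Suppose also that $p$ is not smooth and that $g$ has the chosen color. Then the jump nearest to $p$ is within $10\Lambda\sigma$, and its counter is within $O(\Theta)$ of the chosen residue modulo $\Lambda$. The counter drops by one at each jump of a stretch, so there are $O(\Theta)(h_j+u_j/\Lambda)$ such jumps.

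Hence all block ends in question, calm or not, lie in $O(\Theta)(h_j+u_j/\Lambda)$ intervals of length $\Lambda\sigma$. By Lemma \ref{lem:ruler}, $n_j=O(\Theta^2)(h_j+u_j/\Lambda)$. Now apply \eqref{eq:obst} and \eqref{eq:jumps}.
\end{proof}

\section{From Tasks to Forests}\label{sec:tasks}

A length bounded by a $\mu$-independent multiple of $\sigma_{j-1}$ is \emph{negligible} at level $j$.

\begin{definition}
Tasks are defined by induction on the level. For a vertex $g$, define its \textbf{gate} $Y_g$ to be $\{g\}$ if $\out(g)\ge\sigma$. Otherwise $Y_g$ is the union of the legs of $\bag(g)$ at distance less than $\sigma$ from $g$. The \textbf{far exits} are $F_g=\partial g\setminus Y_g$. A \textbf{good walk} for $g$ goes from a vertex of $V_g$ to $g$, has length at most $R\sigma/4$, and stays at distance at least $3\sigma/4$ from $F_g$.

If $\out(g)\ge\sigma$, then $g$ is a \textbf{candidate} of depth $1$. Otherwise $g$ is a candidate of depth $k+1\le D$ if some task $g'$ of depth $k$ at a lower level has $Y_g\subseteq V_{g'}$ and has a good walk through all of $Y_g$. We take $k$ minimal, fix this walk, and call $g'$ the \textbf{inner task} of $g$.

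For each depth, scan the candidates from old to young. Make $g$ a \textbf{task} unless an already chosen task $g^*\succeq g$ of this depth and level is within distance $\sigma/100$.
\end{definition}

For a task $g$, the gate has negligible diameter, and $d(g,F_g)\ge\sigma$. The goal of this section is the following theorem.

\begin{theorem}\label{thm:engine}
For all $D,R$ there is $\mu$ such that, for every scale sequence, there is a constant number of spanning forests with the following property. If $Q,Q'$ are good walks from $u,v$ for the same task of scale $\sigma$, then one of the forests joins $u$ and $v$ by a path of length at most $(1+12\beta)(|Q|+|Q'|)+2\beta\sigma$.
\end{theorem}

\subsection{Labels}

The \emph{domain} $\Omega_g$ consists of the vertices of $V_g$ that are joined to $Y_g$ by a path of length at most $10\rho$, which lies in $V_g$ except possibly for its last vertex, and stays at distance at least $\sigma/2$ from $F_g$.

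\begin{lemma}\label{lem:pack}
Fix a level, a leg $X$ and a vertex $p$. There are $O(1)$ tasks $g\succeq X$ with $d(g,p)\le30\rho$ and $d(V_X,\Omega_g)\le\sigma/10$.
\end{lemma}

\begin{proof}
Restrict to one depth. The tasks are then pairwise more than $\sigma/100$ apart, so each leg contains $O(1)$ of them. We may thus assume that they are $g_1\prec g_2\prec\dots\prec g_m$. Each $g_k$ has a walk $P_k$ of length $O(\sigma)$ from $V_X$ to $Y_{g_k}$, at distance at least $\sigma/3$ from $F_{g_k}$.

For $i<k$, let $b_{ik}$ be the first vertex of $P_k$ in $\partial g_i$. For fixed $i$ these points lie on $w$ geodesics within $O(\sigma)$ of $p$, so they fall into $O(1)$ sets of diameter $\sigma/1000$. Keep the indices in the largest set for $i=1$, then do the same for the next surviving index, and so on. This leaves $\Omega(\log m)$ indices such that, for each $i$, all $b_{ik}$ are within $\sigma/1000$ of each other.

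Let $l$ be the last surviving index. If $m$ is large, there are $i<k<k'<l$ such that $b_{il},b_{kl},b_{k'l}\in P_l$ are pairwise within $\sigma/1000$. The exit $b_{kl}$ of $g_k$ is within $\sigma/500$ of $b_{ik}\in P_k$, so it belongs to $Y_{g_k}$. Likewise $b_{k'l}\in Y_{g_{k'}}$. Then $d(g_k,g_{k'})<\sigma/100$, a contradiction.
\end{proof}

Order the tasks of each level so that $g$ precedes $g'$ whenever $g\prec g'$. Say that $g$ \emph{sees} a later task $g'\succeq g$ of its level if $d(g,g')\le30\rho$ and $d(V_g,\Omega_{g'})\le\sigma/10$. By Lemma \ref{lem:pack}, every task sees $O(1)$ tasks.

Let $Q$ be a good walk for $g$, truncated at its first vertex in $Y_g$. Divide it at $O(1)$ \emph{cut points}, including its ends, into single edges and subwalks of length at most $\omega$. An earlier task $g''$ of the same level \emph{threatens} $Q$ if some cut point $x\in V_{g''}$ has $d(x,\Omega_{g''})\le\sigma/10$. In that case $g''\preceq g$ and $x\in\Omega_g$, so $g''$ sees $g$.

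For a task $g$ with inner task $g'$, each $y\in Y_g$ starts a suffix of the fixed good walk. We use the same cut points for all these suffixes, apart from their ends. The cut points in $V_{g'}$ then lie on $O(1)$ legs. By Lemma \ref{lem:pack}, $O(1)$ tasks threaten any of these suffixes.

A task $g$ of depth $k$ gets a \emph{label} of length $k$. It is the label of its inner task, if any, followed by a pair $(\chi(g),i)$. We assign labels level by level, and in reverse order within a level. The index $i$ is the least one that differs from the $k$-th index of each task of depth at least $k$ that
\begin{itemize}
\item is reached from $g$ by at most $D$ steps of the relation ``sees'', or
\item threatens one of the suffixes that start in $Y_g$.
\end{itemize}
So $O(1)$ indices suffice. We build one forest for each sequence of at most $D$ pairs. A task is \emph{active} in it if its label is a prefix of the sequence. The active tasks use at most $D$ colors.

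\subsection{Building One Forest}

Every component of the forest has a \emph{center}. We maintain an upper bound $r(x)$ on the forest distance from $x$ to its center. Initially there are no edges and $r=0$. We process the active tasks level by level, in the order fixed above.

The components at the start of a level are its \emph{cells}. The \emph{core} of a current component is the cell that contains its center. We shall see in Section \ref{sec:serve} that the gate of every active task $g$ lies in one cell $\Gamma_g$. This statement and Lemmas \ref{lem:struct}--\ref{lem:serve} are proved together, by induction on the level.

To process $g$, call a component \emph{allowed} if it contains $\Gamma_g$ or its center is in $\Omega_g$. Form the graph on the allowed components in which an edge $ab$ of $G$ has length $r(a)+|ab|+r(b)$. Grow a shortest-path tree of radius $R\sigma$ from the component of $\Gamma_g$, and add its edges to the forest. The other components reached are \emph{absorbed}, and $r$ increases on each by its distance from the root. The root keeps its center.

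\begin{lemma}\label{lem:struct}
When $g$ is processed:
\begin{enumerate}
\item If a component meets $V_g$, then so does its core. Every allowed component, other than that of $\Gamma_g$, lies in $V_g$.
\item $\Gamma_g$ is a core.
\item Each vertex is absorbed at most $D$ times per level, and each absorbing task sees the next. Hence $r\le\rho$, and cells have negligible radius.
\item If $\out(x)\ge100\rho$, then before and after processing $g$, the component of $x$ meets $X_x$ in a subpath that contains its center. On this subpath $r$ equals the distance to the center.
\end{enumerate}
\end{lemma}

\begin{proof}
By induction, a vertex outside the core of its component lies in $V_{g'}$ for an earlier task $g'$ in the core. If this vertex is in $V_g$, then $g'\preceq g$. Conversely, if the core lies in $V_g$, then so does the component. A cell other than $\Gamma_g$ with center in $\Omega_g$ contains no exit of $g$, so it lies in $V_g$. This proves Item 1.

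If an earlier task $g'$ absorbed $\Gamma_g$, then $g\in V_{g'}$, so both lie on one leg. If either has depth greater than $1$, its gate contains that leg, and $\Gamma_g=\Gamma_{g'}$. Otherwise $g'$ sees $g$, and they are not both active. This proves Item 2.

Suppose that $g'$ and then $g$ absorb the same vertex. The center of $\Gamma_{g'}$ is in $\Omega_g$, so $g'$ sees $g$. Among $D+1$ successive absorbing tasks two would have equal depth and different labels. This proves Item 3.

For Item 4, a nearby task that absorbs a vertex of $X_x$ must lie on $X_x$ and have depth $1$. No two such active tasks are within $30\rho$ of each other. So when one is processed, the nearby components meet $X_x$ in the same subpaths as their cores. They are allowed, and their distance from the root is the distance between the centers along $X_x$. The task therefore absorbs an interval of them.
\end{proof}

We use the following observation twice.
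\begin{quote}
$(*)$ Suppose that a sequence of distinct cells, each adjacent to the next, stays within $\sigma/100$ of one of its members $A\subseteq V_g$, and that the center of $A$ is in $\Omega_g$. Then its first or its last cell lies in $V_g$.
\end{quote}
Otherwise, on each side of $A$ some cell contains an exit of $g$. Neither exit is far, so both cells are $\Gamma_g$.

\subsection{The Total Loss}

A \emph{trace} of a walk divides it into subwalks, called \emph{visits}, separated by single edges. Both ends of each visit must lie in one component. The \emph{cost} of the trace is the total length of the separating edges, plus $r(a)+r(b)$ for each visit from $a$ to $b$. To \emph{merge} two visits is to replace them, and everything between them, by one visit. Merging visits to the same component does not increase the cost.

\begin{lemma}\label{lem:loss}
After level $J$, every refined walk $W=W(\gamma)$ has a trace of cost at most $(1+12\beta)|\gamma|+C\sigma_J$, where $C$ does not depend on $\mu$.
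\end{lemma}

\begin{proof}
Start with one-vertex visits, at cost $|W|$. At the start of a level, divide $W$ greedily into \emph{pieces} of length at most $\omega$, separated by single edges. Merge visits until those that meet any one piece go to distinct cells. Call the resulting visits \emph{atoms}.

When $g$ is processed, consider the visits to the root component and to the absorbed components. Call the latter \emph{contacts}. Link two consecutive such visits if the subwalk between them stays within $3\rho$ of $g$. A \emph{group} is a maximal linked sequence that contains a contact. Merge each group into one visit. By induction, every visit stays within $5\rho$ of its center, and every atom stays within $2\omega$ of the center of its cell.

Merging a group increases the cost by at most $2R\sigma$. There is no increase if the trace leads through allowed components from the first visit of the group to a visit of the root, and from the same or a later visit of the root to the last visit. This is because the new edges form a shortest-path tree. We call such a group \emph{free}. Choose one contact in each group, and call its last vertex the \emph{anchor}.

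\begin{claim}\label{cl:crude}
At each level, a piece contains the anchors of $O(1)$ groups.
\end{claim}

\begin{proof}
Each task has at most one such group. Consider a cell with an atom that meets the piece, and the first task $g$ that absorbs it. By $(*)$, the first or the last such cell lies in $V_g$. Lemma \ref{lem:pack} leaves $O(1)$ choices for $g$. All later absorbing tasks are reached from these by at most $D$ steps of ``sees''.
\end{proof}

\begin{claim}\label{cl:straight}
If the anchor lies on a leg subpath of $W$, at distance at least $1000\rho/\beta$ from both its ends, then the group is free.
\end{claim}

\begin{proof}
The anchor has $\out\ge1000\rho$, and the whole group lies on this subpath. By Item 4 of Lemma \ref{lem:struct}, the group runs through an interval of absorbed components that includes the root.
\end{proof}

\begin{claim}\label{cl:smooth}
Suppose that the anchor lies in the refinement of a block with smooth start $p$, and that all blocks of its ascent $\pi$ within $100\rho$ of $p$ have length at most $\Theta^*\sigma$. Then the group is free.
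\end{claim}

\begin{proof}
Write $x\approx y$ for $d(x,y)=O(\omega)$. By (S1), near $p$ the walk $W$ follows $\pi$ within distance $2\omega$, in blocks of length at most $\omega$. Let $x\approx a\in\pi$. Applying (S2) to the geodesic between $x$ and a record near $a$ shows two things. First, $x$ is younger than the records more than $O(\omega)$ after $a$. Second, $x$ is not $\preceq$ any record more than $O(\omega)$ before $a$.

Let $g$ be any task of this level for which some $x\in\Omega_g$ has $d(x,g)\le\rho$ and $x\approx a$, where $a\in\pi$ is within $20\rho$ of $p$. Let $a^*$ be the first record from $a$ onward that is outside $V_g$. Either $a^*\approx a$, or (S2) applies to the path that joins $x$ to $Y_g$. In both cases $a^*$ exists, and a vertex of this path is $\approx a^*$. An exit of $g$ is therefore $\approx a^*$, and it cannot be far. So $g\approx a^*$.

Now let $z\in V_g$ and $z\approx a'\in\pi$. Since $z\preceq g$, the point $a'$ is at most $O(\omega)$ after $a^*$. Moreover, $\pi$ stays at distance at least $0.9\sigma$ from $F_g$ between $a'$ and $a^*$. This is clear for points $\approx a^*$. If $a'$ is earlier, take a record $q\approx a^*$ with $z\preceq q$ and $g\not\preceq q$. Both $q$ and $g$ are ancestors of $z$, so $q\prec g$. By (S2), a path of length less than $\sigma$ from an earlier vertex of $\pi$ to $\partial g$ passes through a point $\approx g$. The bound follows from $d(g,F_g)\ge\sigma$.

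Consequently:
\begin{quote}
$(\dagger)$ Take an atom in this part of $W$, within $4\rho$ of $g$, whose cell meets $V_g$ and is not $\Gamma_g$. Then its cell lies in $V_g$ and has its center in $\Omega_g$. The same holds for the following atoms until an atom of $\Gamma_g$ is reached, which happens at most $O(\omega)$ after $a^*$.
\end{quote}
Indeed, none of these cells contains a far exit, and $W$ itself supplies the path to $Y_g$.

Apply $(\dagger)$ to the tasks that successively absorbed the cell of an atom within $10\rho$ of $p$. It shows that the core of the current component of this cell is the cell of the same atom or of a later one.

Now let $g$ be the task of our group, and take any contact. The core of its component has its center in $\Omega_g$, so $(\dagger)$ applies to $g$. Follow the trace forward. Each next visit starts in $\Gamma_g$ or in $V_g$. In the second case its core meets $V_g$, by Lemma \ref{lem:struct}, and is the cell of a later atom. By $(\dagger)$ its component is allowed. So the trace reaches the root through allowed components, within distance $3\rho$ of $g$. This applies to the first visit of the group, if it is a contact, and shows that the last visit is to the root.
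\end{proof}

It remains to count the other pieces. Choose a large constant $m$ and a rapidly increasing sequence $100\rho/\sigma=\Theta_1<\dots<\Theta_{m+1}$, and take $\Theta^*\ge3\Theta_{m+1}$. Given $i\le m$, call a block \emph{short} at scale $\sigma$ if its length is at most $\Theta_i\sigma$, \emph{long} if it exceeds $\Theta_{i+1}\sigma$, and \emph{medium} otherwise. A block is medium for at most one choice of $i$ and level. Fix $i$ so that the medium blocks in the whole recursion, over all levels, have total length at most $2|\gamma|/m$.

At a given level, call $\gamma$ \emph{exposed}, and also every gap of a long block of an exposed geodesic. Then $W$ is composed of the top subpaths, the refined short and medium blocks, and the leg and edge parts of the long blocks, of the exposed geodesics. By Claims \ref{cl:straight} and \ref{cl:smooth}, the anchor of a group that is not free lies in one of three kinds of places. By Claim \ref{cl:crude}, each piece there costs $O(\sigma)$.

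\begin{enumerate}
\item A medium block $B$, or a short block within $100\rho$ of it. These occupy $O(|B|/\sigma)$ pieces. The total cost is $O(|\gamma|/m)$.

\item A place near an end of a top subpath, or near an end of a part of a long block, or in a short block within $100\rho$ of a long one. There are $O(\Theta_i)$ such pieces for $\gamma$ and for each long block. The scales at which $B$ is long sum to at most $2|B|/\Theta_{i+1}$. The total cost is $O(\Theta_i)(|\gamma|/\Theta_{i+1}+\sigma_J)$.

\item A short block whose start is not smooth and is within $3\Theta_i\sigma$ of an active task. Apply Lemma \ref{lem:balance} to the $D$ active colors and to each ascent, up to the last level at which it is exposed. The total cost is $O(\Theta_i^3)(|\gamma|/\Lambda+|\gamma|/\Theta_{i+1}+\sigma_J)$.
\end{enumerate}
By the order in which the constants were chosen, the sum is at most $\beta|\gamma|+C\sigma_J$.
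\end{proof}

\subsection{Proof of Theorem \ref{thm:engine}}\label{sec:serve}

\begin{lemma}\label{lem:serve}
Let $g$ be active, and let $Q$ be a good walk from $y$ that no active task threatens. After $g$ is processed, $y$ is in the component of $g$, and $r(y)\le(1+12\beta)|Q|+\beta\sigma$.
\end{lemma}

\begin{proof}
Replace each subwalk of length at most $\omega$ between cut points by the refined walk of the geodesic between its ends. Take its trace after the previous level, from Lemma \ref{lem:loss}, and merge repeated visits. Concatenate these traces and the single edges, and stop on reaching $\Gamma_g$. There are $O(1)$ cut points, so the cost is at most $(1+12\beta)|Q|+\beta\sigma\le R\sigma$.

Every cell visited before $\Gamma_g$ is within $3\omega$ of $Q$, so it contains no far exit. Thus it lies in $V_g$ and has its center in $\Omega_g$. If an earlier task had absorbed it, then by $(*)$ that task would threaten $Q$. So these cells are cores of allowed components, and $r$ is unchanged on them. The shortest-path tree of $g$ therefore reaches $y$ within the stated cost.
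\end{proof}

Let $g$ be active, with inner task $g'$. Then $g'$ is active. Consider a task that threatens a suffix starting in $Y_g$. If its depth is at most that of $g'$, it is inactive because it sees $g'$. Otherwise it is inactive by the choice of the index of $g$. By Lemma \ref{lem:serve}, $Y_g$ lies in one cell. This completes the induction on levels.

Finally, let $Q,Q'$ be good walks for a task $g$, and take the forest whose sequence is the label of $g$. Deeper tasks are inactive there, and so are the other tasks that see $g$. So Lemma \ref{lem:serve} applies to both walks. \qed

\section{Tree Covers for Graphs of Bounded Treewidth}\label{sec:tw}

We show that, for one of $O(1)$ scale sequences, a given pair has two good walks of nearly optimal total length.

\begin{lemma}\label{lem:hub}
For a connected subgraph $Q$ and $\nu>0$, there is a walk $P$ of length at most $\nu$ from $Q$ to a vertex $h$, such that every $x\in Q\cup P$ lies in $V_h$ and satisfies
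\[d(x,V\setminus V_h)\ge\min\{\nu/2,\ d(x,h)/4\}.\]
\end{lemma}

\begin{proof}
Let $P_0=Q$. Let $h_i$ be a vertex of the $\nu2^{-i}$-neighborhood of $P_{i-1}$ on its top leg, and let $P_i$ be a shortest path from $P_{i-1}$ to $h_i$. Then $h_1\preceq h_2\preceq\cdots$, and the sequence eventually stays at a vertex $h$. For $x\in P_i$, the ball of radius $\nu2^{-i-1}$ around $x$ lies in $V_h$. If $i\ge1$, then also $d(x,h)\le\nu2^{1-i}$. Take $P$ along $P_1,P_2,\dots$.
\end{proof}

\begin{lemma}\label{lem:scales}
Fix $D,q$ and $c\ge1$. There are $O(1)$ choices of $R$ and a scale sequence, each satisfying the requirement $\mu=\mu(R)$ of Theorem \ref{thm:engine}, such that any $q$ numbers from a given finite set of positive reals lie in the \emph{windows} $[c\sigma_j,R\sigma_j/20]$ of one of them.
\end{lemma}

\begin{proof}
Let $R_0=\lceil40c\rceil$ and $R_{i+1}=R_i\mu(R_i)$, and let $2^P$ exceed $\mu(R_0),\dots,\mu(R_q)$. There are $O(1)$ sets of powers of two that are invariant under multiplication by $2^P$. Start with one orbit for each of the $q$ numbers, so that the windows for $R_0$ cover them. If two consecutive scales have ratio less than $\mu(R_i)$, delete the orbit of the larger one and pass to $R_{i+1}$. The numbers remain covered. This happens fewer than $q$ times. Finally, truncate to the relevant range.
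\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tw}]
Let $S(z)$ be the set of the at most $2w$ numbers $d(z,Z)$ and $|Z|$, for $Z\in\bag(z)$. A \emph{demand} $(Q,\Delta,\nu)$ consists of a connected subgraph $Q$ of total weight at most $\Delta$, and a precision $\nu$. For a pair $u,v$ we build a tree of demands. Its root is their geodesic, with $\Delta=d(u,v)$ and $\nu=\beta\Delta$.

\paragraph{The tree of demands.}
For a demand, take $h$ and $P$ from Lemma \ref{lem:hub}. Consider each pair $\eta<\zeta$ of consecutive elements of $(S(h)\cup\{\nu\})\cap[0,\nu]$ with $\eta\le\zeta/1000$. Let $\eta(z)$ be the largest element of $S(z)$ below $\zeta$. Start at $z=h$. While $\eta(z)>0$ and some $z'\succeq z$ within $10\eta(z)$ of $z$ has $\eta(z')\le\eta(z)/2$, move to $z'$.

We end at a vertex $g\succeq h$ with $d(g,h)\le20\eta$. Put $\eta'=\eta(g)$. Suppose that $\eta'>0$ and that all legs of $\bag(g)$ within $\eta'$ of $g$ have length at most $\eta'$. Then we create a child demand. It consists of these legs and of shortest paths to them from $g$, with $\Delta'=2w\eta'$ and $\nu'=\eta'/2$.

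This tree has height at most $2w$. Indeed, suppose that successive children are created at $g_1\preceq\dots\preceq g_m$. We have $\zeta_{i+1}\le\eta_i'/2$ and $d(g_i,g_{i+1})\le3\eta_i'$, so $d(g_i,g_m)\le10\eta_i'$. By the stopping rule, $S(g_m)$ meets each of the $m$ disjoint intervals $(\eta_i'/2,\zeta_i)$.

So the tree has $O(1)$ demands. Apply Lemma \ref{lem:scales}, with $D=2w+1$ and $c=20/\beta$, to their numbers $\Delta,\nu$ and the positive elements of their sets $S(h)$. Since $\Delta/\nu=O(1)$ and $\mu$ is large, $\Delta$ and $\nu$ share a window. Call its scale $\sigma$ the scale of the demand.

\paragraph{Finding the tasks.}
We show, from the leaves up, that each demand has a task $g^*$ at its scale with $Q\subseteq V_{g^*}$, and a walk of length at most $\nu+\sigma$ from $Q$ to $g^*$, such that $Q$ and this walk are at distance at least $3\sigma/4$ from $F_{g^*}$. The depth of $g^*$ is at most one more than the height of the demand. A tour of $Q$ followed by this walk is then a good walk.

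Take the consecutive elements $\eta<\sigma<\zeta$. Then $\eta$ is negligible and $\zeta\ge20\sigma/\beta$. Let $g$ be the corresponding vertex. If a child was created, it has a lower scale and contains $Y_g$, so $g$ is a candidate. If $\eta'=0$, then $g$ is a candidate of depth $1$. Otherwise a leg of $\bag(g)$ within $\eta'$ of $g$ has length at least $\zeta$. Move $g$ to the nearest vertex of that leg. There $\out(g)\ge\beta\zeta\ge20\sigma$, by Item 2 of Theorem \ref{thm:legs}.

In all cases we have a candidate $g\succeq h$ at negligible distance from $h$, with $d(g,F_g)\ge20\sigma$. Every $x\in Q\cup P$ has $d(x,F_g)\ge\sigma$. This is immediate if $d(x,h)\le10\sigma$, and follows from Lemma \ref{lem:hub} otherwise.

Take a task $g^*\succeq g$ of the same depth within $\sigma/100$ of $g$. A path from $x$ to $F_{g^*}$ leaves $V_g$ through $F_g$ or through $Y_g$. Either way it has length at least $3\sigma/4$. Extend $P$ by the geodesic from $h$ to $g^*$. This proves the assertion.

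For the root we get good walks from $u$ and $v$ of total length at most $d(u,v)+2(\nu+\sigma)$, where $\sigma\le\nu=\beta d(u,v)$. Theorem \ref{thm:engine} gives stretch $1+O(\beta)$.
\end{proof}

\section{Tree Covers for Planar Graphs}\label{sec:planar}

\subsection{A Contraction of Bounded Treewidth}

Suppose that each leg is divided into $O(1)$ subpaths, called \emph{zones}, each with a center. Let $r(x)$ now denote the distance from $x$ to the center of its zone. Let $H$ be obtained by contracting the zones and giving an edge $ab$ the length $r(a)+|ab|+r(b)$. The bags of the legs give a tree decomposition of $H$ of width $O(1)$. A spanning tree $T$ of $H$ lifts to a spanning tree of $G$, in which $u$ and $v$ are at distance at most $r(u)+d_T(u,v)+r(v)$.

To \emph{straighten} a walk $W$, process the legs $X$ from old to young. In each maximal subwalk inside $V_X$, replace the portion between its first and last vertices on $X$ by a subpath of $X$. The result is a sequence of leg subpaths joined by edges. Their ends are its \emph{turning points}. On the original walk, the first ends form a separated set, and so do the last ends. Straightening increases neither the length nor the values $\lambda$ of the turning points.

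Moving along a leg between two centers has the same length in $H$ as in $G$. So for a walk $W$ from $u$ to $v$,
\begin{equation}\label{eq:H}
r(u)+d_H(u,v)+r(v)\le|W|+2\sum_{x\text{ turning}}r(x).
\end{equation}

First take as zones the half-legs $\{x:e(x)=c\}$, with centers $c$, and denote the resulting metric by $d_0$. Let $c,c'$ be ends of legs. By \eqref{eq:H} and Lemma \ref{lem:sum},
\begin{equation}\label{eq:crude}
d_0(c,c')=O(d(c,c')+S)\quad\text{if }\out\le S\text{ within distance }2d(c,c')\text{ of }c.
\end{equation}

We refine these zones. Let $k=\lceil3/\beta^2\rceil$, let $K$ be given by Lemma \ref{lem:shade}, and let $M\ge3K$ be a large constant. Let $\vartheta>0$ be sufficiently small in terms of these. Let $\bag^k(c)$ be the set of legs reached from $X_c$ by applying $\bag$ at most $k$ times. The \emph{landmark distances} of an end $c$ are
\[d(c,Z),\quad d(c,c'),\quad d_0(c,c')\qquad\text{for }Z\in\bag^k(c)\text{ and ends }c'\text{ of }Z.\]
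A vertex $x$ is \emph{generic} if $s(x)>0$ and $e(x)$ has no landmark distance in $[\vartheta s(x),s(x)/\vartheta]$.

Each half-leg has $O(1)$ maximal generic subpaths, and each of them becomes a zone. Divide the other vertices into $O(1)$ zones, on each of which $s$ varies by a factor of at most $1+\vartheta$. The center of a zone is its vertex with least $s$. This defines $H$. We have $r(x)\le s(x)$ always, and $r(x)\le\vartheta s(x)$ for non-generic $x$. Between ends of legs, $d\le d_H\le d_0$.

\subsection{Proof of Theorem \ref{thm:planar}}

The cover has two parts. The first is the lift of a cover of $H$ with stretch $1+\beta$, from Theorem \ref{thm:tw}. For the second, let $\eta\le\beta^2/10$ be a small constant. Take the forests of Theorem \ref{thm:engine} with $D=1$ and $R=\lceil1000/\eta\rceil$, for the $\log_2\mu$ sequences $\sigma_j=2^i\mu^j$.

Fix $u,v$, and measure lengths in units of $d(u,v)$. Let $W$ be the refined walk of their geodesic. Call the pair \emph{isolated} if some path of length at most $3\beta$ leads from $W$ to a vertex $y$, such that $W$ and this path are at distance at least $\eta$ from $V\setminus V_y$.

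For an isolated pair take a scale $\sigma\in(\eta/20,\eta/10]$. Then $y$ is a candidate of depth $1$, so $X_y$ contains a task within $\sigma/100$ of $y$. It has good walks from $u$ and $v$ of total length $1+O(\beta)$, and the second part of the cover serves the pair.

So assume that the pair is not isolated. We show that $r(u)+d_H(u,v)+r(v)\le1+O(\beta)$.

\paragraph{Step 1: the top of the walk.}
We obtain a walk $W^+$ such that its vertices on its top leg have $s\le\beta$. If the vertices of $W$ on its top leg $T$ have $\out<\beta^2$, take $W^+=W$. Otherwise let $y\succeq T$ be an oldest vertex within $2\eta$ of $W$ with $\out(y)\ge\beta^2$. As the pair is not isolated, some $p\in W$ is within $\eta$ of an exit $b$ of $y$. Insert at $p$ a \emph{detour}, consisting of the refined walk from $p$ to $b$ and its reverse. The new top leg is older than $y$, and the detour stays within $2\eta$ of $W$. So its vertices on that leg have $\out<\beta^2$, as required.

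Straighten $W^+$, and write $\lambda^+$ for the function $\lambda$ of the result. The turning points on $W$ form four separated sets: first or last ends, before or after $p$. By Lemma \ref{lem:sum}, their values $s$ sum to $O(1)$. Similarly, the values $s$ of the turning points on the detour sum to at most $O(\eta)+4\beta$.

Call a turning point $z$ \emph{exceptional} if it is on the detour, or if $\lambda(z)<\eta$ and the subwalk of $W$ that realizes $\lambda(z)$ passes through $p$. For points of the second kind, the subwalk from $z$ to $p$ lies in $V_z$. Within one separated set, $\out(z)$ is thus at most the distance along $W$ to the next such point away from $p$, or at most $\eta$ for the last one. So their values $s$ sum to $O(\eta)$. Every other turning point has $\lambda^+\le3\lambda$, and $O(1)$ of them have $\lambda=\infty$. For small $\eta$ we conclude that
\begin{equation}\label{eq:exc}
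\sum_{z\text{ exceptional}}s(z)=O(\beta),\qquad\sum_{z\text{ not exceptional},\ \lambda^+(z)<\infty}\lambda^+(z)=O(1).
\end{equation}

\paragraph{Step 2: chains around an apex.}
The \emph{parent} of a turning point $z$ is the nearest vertex outside $V_z$ along the straightened walk, with ties broken towards $u$. It is a turning point on a leg of $\bag(z)$.

Let $x$ be a generic turning point on $W$, and put $c=e(x)$ and $s=s(x)$. Its \emph{chain} follows parents from $x$. It stops after $k$ links, or on the top leg, or at a point $z$ with $\lambda^+(z)>Ms$. Each member $z$ is within $kMs$ of $x$ and has $X_z\in\bag^k(c)$. As $x$ is generic, $d(c,X_z)<\vartheta s$.

Call $x$ \emph{obstructed} if some vertex within $2\vartheta s$ of $c$ has $\out\ge10Ks$. Suppose that $x$ is not obstructed. Then $X_z$ has an end within $O(Ks)$ of $c$, and so $d(c,e(z))=O((K+kM)s)$. Genericity gives $d(c,e(z))<\vartheta s$. By \eqref{eq:crude}, $d_0(c,e(z))=O(Ks)$. Using genericity once more,
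\begin{equation}\label{eq:hop}
d_H(e(x),e(z))<\vartheta s(x)\quad\text{for every member $z$ of the chain of }x.
\end{equation}

Next, suppose that $x$ is obstructed and $s>1/K$. Since $|W^+|\le3\le Ms$, its chain reaches the top leg or has $k$ links. The members lie on distinct legs, so in either case some member $z$ has $s(z)\le\beta$. As before, $d(c,e(z))<\vartheta s$. Since $s\le3/\beta$, a vertex with $\out\ge10$ lies within $3\beta$ of $W$. The pair is then isolated, a contradiction. So all obstructed points are $K$-shaded, and by Lemma \ref{lem:shade} their values $s$ sum to at most $4\beta$.

\paragraph{Step 3: rerouting.}
A \emph{run} is a connected component of the union of the chains of the unobstructed generic turning points on $W$. Its \emph{span} is the subwalk between its first and last members.

The subwalks that join points to their parents do not cross. Indeed, the interior of the subwalk of $z$ lies in $V_z$. So two crossing subwalks would start on the same leg and point towards each other, contrary to the choice of nearest vertices. Hence spans are nested or disjoint. We keep the runs with maximal spans.

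For such a run, with first member $f$ and last member $f'$, replace the span by the following route in $H$. Go along the leg from $f$ to $e(f)$, then by a shortest path to $e(f')$, and then along the leg to $f'$. Including the terms for $f$ and $f'$ in \eqref{eq:H}, this costs at most $s(f)+d_H(e(f),e(f'))+s(f')$.

Let $\Delta$ be the sum of $2\vartheta s(x)$ over the chains of the run. By \eqref{eq:hop}, the points $e(z)$ of its members are pairwise within $\Delta$ in $H$. By the triangle inequality, the new cost exceeds the length of the span by at most
\[2\min_z s(z)+3\Delta,\]
where $z$ ranges over the run. The terms $\Delta$ sum to $O(\vartheta)$. To bound the minima, pick one chain in each run.
\begin{itemize}
\item If it has $k$ links, the span has length at least $k\beta\min_zs(z)$. These runs contribute at most $3/(k\beta)\le\beta$.
\item If it ends on the top leg, the minimum is at most $\beta$. There are at most two such runs.
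\item If it ends at $z$ because $\lambda^+(z)$ is large, the minimum is at most $\min\{s(z),\lambda^+(z)/M\}$. By \eqref{eq:exc}, these runs contribute $O(\beta)+O(1/M)$.
\end{itemize}
A turning point outside the spans is non-generic, obstructed, or on the detour. The values $r$ of these points sum to $O(\vartheta)+O(\beta)$. For large $M$ and small $\vartheta$, the total length is $|W^+|+O(\beta)=1+O(\beta)$. So the first part of the cover serves the pair. \qed

\section{Bounded Genus and Path-Reporting Oracles}\label{sec:app}

\begin{corollary}\label{cor:genus}
Suppose that $G$ becomes planar after deleting $p$ paths in turn, each a geodesic of the graph that remains at its turn. Then $G$ has a spanning tree cover with stretch $1+\epsilon$ and size $O_\epsilon(p+1)$. In particular, graphs of Euler genus $g$ have such covers of size $O_\epsilon(g+1)$.
\end{corollary}

\begin{proof}
For the last statement, a tree-cotree decomposition \cite{Epp03} of a shortest-path tree gives $2g$ geodesics of $G$ whose deletion leaves a planar graph. In both settings, by Theorem \ref{thm:planar} it suffices to serve, in an arbitrary graph, the pairs whose geodesic meets a given geodesic $Q$.

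For each power of two $\delta$, take a maximal $\epsilon\delta$-separated set on $Q$. Split it into $O(1/\epsilon)$ classes with pairwise distances greater than $4\delta$. Fix a class number and a residue of $\log_2\delta$ modulo $\lceil\log_2(2/\epsilon)\rceil$, and take the balls of radius $2\delta$ around the selected points. Each vertex outside $Q$ that lies in such a ball points along the geodesic to the center of the smallest one. The pair (scale, distance to the center) decreases lexicographically along pointers, so the pointers and $Q$ form a forest.

Let $u$ be in a selected ball with center $x$ and scale $\delta$. Its pointers follow the geodesic to $x$ until they reach $Q$ or enter a smaller ball. In the latter case they reach $Q$ within a further $O(\epsilon\delta)$. So the forest joins $u$ to $x$ with additive error $O(\epsilon\delta)$. Given a pair $u,v$, take $\delta\in[d(u,v),2d(u,v))$ and a point $x$ within $\epsilon\delta$ of their geodesic. Finally, rescale $\epsilon$.
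\end{proof}

\begin{corollary}
For fixed $\epsilon>0$, graphs of bounded genus and graphs of bounded treewidth have $(1+\epsilon)$-approximate distance oracles of size $O(n)$ that return an estimate in $O(1)$ time, and a corresponding path in $O(1)$ additional time per edge.
\end{corollary}

\begin{proof}
Store parents, root distances and a constant-time LCA structure \cite{HT84} for each tree of the cover. Answer a query in the tree that gives the smallest distance.
\end{proof}

\begin{corollary}
Every connected weighted planar graph has a spanning tree cover with stretch $1+\epsilon$ and size $O_\epsilon(1)$, in which each tree weighs $O(1+1/\epsilon)$ times a minimum spanning tree.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:planar} to the greedy $(1+\epsilon)$-spanner. Its weight is at most $1+2/\epsilon$ times that of a minimum spanning tree \cite{ADDJS93}. Then rescale $\epsilon$.
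\end{proof}

\end{document}
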